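\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\w}{\wedge}
\newcommand{\pa}{\partial}
\newcommand{\db}{\overline\partial}
\newcommand{\ddb}{i\partial\overline\partial}
\newcommand{\ol}{\overline}
\newcommand{\ome}{\omega}
\newcommand{\Ome}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\cH}{\mathcal H}

\title{On the uniform stability of K\"ahler structures\\ and tamed complex threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\footnotetext{2020 \textit{Mathematics Subject Classification}. Primary 53C55; Secondary 32G05, 32J27.}
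\footnotetext{\textit{Key words and phrases}. Stability of K\"ahler structures, taming symplectic forms, pluriclosed metrics, $\pa\db$-lemma.}

\begin{abstract}
We show that K\"ahler structures are stable in the $C^0$ topology, with a radius of stability that depends only on the dimension. More generally, a compact complex $n$-fold is K\"ahler if it is tamed by a symplectic form whose $(2,0)$-part is at most a dimensional constant times its $(1,1)$-part. In dimension three we replace smallness by a cohomological condition: a tamed compact complex threefold is K\"ahler if and only if $h^{2,0}=h^{0,2}$. We also show that every pluriclosed threefold satisfying the $\pa\db$-lemma is K\"ahler.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X=(M,J)$ be a compact connected complex manifold of dimension $n$. By a theorem of Kodaira and Spencer \cite{KS}, small deformations of a K\"ahler manifold are K\"ahler. Belgun \cite{Bel} found that this fails for locally conformally K\"ahler structures, that is, for K\"ahler forms with values in a flat real line bundle $L$. Goto \cite{Go} isolated a cohomological condition, the $\pa\db$-lemma at degree $(0,2)$, under which stability holds for any $L$. For trivial $L$ this gave a new proof of the theorem of Kodaira and Spencer.

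Both proofs are perturbative. The new complex structure has to be close to $J$ together with some of its derivatives, and the admissible distance depends on Green operators of $X$. One property of a K\"ahler form $\Ome$, however, survives every deformation that is small in $C^0$: it \emph{tames} the new complex structure, which means that its $(1,1)$-part is positive definite. The non-perturbative form of the stability problem is thus the question of Li--Zhang \cite{LZ} and Streets--Tian \cite{ST}: is every compact complex manifold tamed by a symplectic form K\"ahler?

The answer is affirmative for surfaces \cite{LZ,ST}, for Fujiki's class $\mathcal C$ \cite{Ch1}, for nilmanifolds \cite{EFV} and for twistor spaces \cite{Ve}. Dinew and Popovici \cite{DiP} proposed a variational approach for threefolds. In a related direction, Liu, Rao and Yang \cite{LRY} used $L^2$ estimates to extend holomorphic forms over large deformations, and Liu and Shen \cite{LS} gave a criterion, in terms of Beltrami differentials, for the fibres of an analytic family to stay K\"ahler over a large region.

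In this paper we take $L$ to be trivial and obtain two stability theorems that are independent of any family. Write a taming form as $\Ome=\ome+\phi+\ol\phi$, where $\ome$ is of type $(1,1)$ and $\phi$ is of type $(2,0)$. Put $\ka(\Ome)=\sup_X|\phi|_\ome$.

\medskip
{\sc Theorem 2.2} (abridged). {\it There is a constant $A_n$, depending only on $n$, with the following property. If $X$ is tamed by $\Ome$ and $A_n\ka(\Ome)<1$, then $X$ has a K\"ahler form $\hat\ome\ge(1-A_n\ka(\Ome))\,\ome$.}
\medskip

There is no cohomological hypothesis here, and no bound on curvature, diameter or derivatives. In particular every integrable complex structure within a dimensional $C^0$-distance of a K\"ahler structure is K\"ahler (Corollary \ref{cor:C0}). For threefolds, Goto's condition allows us to drop smallness altogether.

\medskip
{\sc Theorem 2.4} (abridged). {\it A tamed compact complex threefold is K\"ahler if and only if it satisfies the $\pa\db$-lemma at degree $(0,2)$, and if and only if $h^{2,0}=h^{0,2}$.}
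\medskip

We do not settle the question of Li--Zhang and Streets--Tian in general. For threefolds, Theorem 2.4 reduces it to one equality of Hodge numbers.

Both proofs start from a closed $(1,1)$-form $\xi$ provided by the $\pa\db$-lemma. We have no pointwise control of $\xi$, so we follow the non-closed forms $\xi+t\ome$ as $t$ decreases. We use the induction on subvarieties of Demailly and P\u aun \cite{DP}, together with Chiose's combination \cite{Ch2} of Lamari's duality and the Monge--Amp\`ere equation, as sharpened by Popovici \cite{Po}. The difficulty is that the Monge--Amp\`ere volume of a non-closed form depends on the potential and might collapse (compare \cite{GL}). For Theorem 2.2 we exclude collapse by estimates that are uniform over all subvarieties. For Theorem 2.4 we use the pointwise Hodge index inequality, as Buchdahl \cite{Bu} did on surfaces. It gives a differential inequality for the volume up to a sign, and we determine the sign by cutting off the torsion near a subvariety.

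Section 2 contains the precise statements and Section 3 a criterion for positivity. Theorem 2.2 is proved in Section 4 and Theorem 2.4 in Section 5. In Section 6 we give applications, and we see from Inoue surfaces that Theorem 2.2 does not extend to non-trivial $L$.

\section{Stability theorems}

Forms are smooth unless otherwise stated. A real $2$-form $\Ome=\ome+\phi+\ol\phi$ is a \emph{taming form} if $d\Ome=0$ and $\ome>0$. Then $\pa\phi=0$ and $\pa\ome=-\db\phi$. In particular $\ome$ is \emph{pluriclosed}, that is, $\pa\db\ome=0$. The next definition is \cite[Definition 2.1]{Go} for trivial $L$.

\begin{definition}
The manifold $X$ satisfies the \emph{$\pa\db$-lemma at degree $(0,2)$} if for every $\db$-closed $(0,2)$-form $\beta$ there is a $(0,1)$-form $\gamma$ with $\pa\beta=\pa\db\gamma$.
\end{definition}

By conjugation, this means that every $\pa$-closed $(2,0)$-form is the sum of a $d$-closed $(2,0)$-form and a $\pa$-exact one. Suppose that this holds and that $\Ome$ is a taming form. Writing $\phi=\sigma+\pa\alpha$ with $d\sigma=0$, we get
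\begin{equation}\label{eq:xi}
\Ome=\xi+\sigma+\ol\sigma+d(\alpha+\ol\alpha),\qquad \ome=\xi+\db\alpha+\pa\ol\alpha,
\end{equation}
where $\xi$ is a closed real $(1,1)$-form.

\begin{theorem}\label{th:pinched}
For every $n$ there are constants $A_n,B_n\ge1$ with the following property. Let $\Ome=\ome+\phi+\ol\phi$ be a taming form on a compact complex $n$-fold $X$, and assume that $\ka=\sup_X|\phi|_\ome<1/A_n$. Then $X$ has a K\"ahler form $\hat\ome$ such that
\begin{enumerate}
\item[\rm(i)] $[\Ome]=[\hat\ome]+[\sigma+\ol\sigma]$ in $H^2(X,\mathbb R)$ for a holomorphic $2$-form $\sigma$,
\item[\rm(ii)] $\hat\ome\ge(1-A_n\ka)\,\ome$,
\item[\rm(iii)] $\int_X|\hat\ome-\ome|_\ome\,\ome^n\le B_n\ka\int_X\ome^n$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:C0}
For every $n$ there is $\delta_n>0$ with the following property. Let $(M,J,g)$ be a compact K\"ahler $n$-fold, and let $J'$ be an integrable complex structure on $M$ with $\delta=\sup_M|J'-J|_g<\delta_n$. Then $(M,J')$ has a K\"ahler metric $g'\ge(1-\delta/\delta_n)\,g$.
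\end{corollary}

\begin{theorem}\label{th:three}
For a compact complex threefold $X$ the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $X$ is K\"ahler,
\item[\rm(ii)] $X$ has a taming form and $h^{2,0}=h^{0,2}$,
\item[\rm(iii)] $X$ has a taming form and satisfies the $\pa\db$-lemma at degree $(0,2)$,
\item[\rm(iv)] $X$ has a Hermitian form $\ome=\xi+\db\alpha+\pa\ol\alpha$, where $\xi$ is a closed real $(1,1)$-form and $\alpha$ is a $(1,0)$-form.
\end{enumerate}
Moreover, in {\rm(iv)} the form $\xi+\ddb u$ is K\"ahler for some function $u$.
\end{theorem}

\section{A criterion for positivity}

We use the following known results. Let $N$ be a compact connected complex $k$-fold. A \emph{Gauduchon form} on $N$ is a strictly positive $\pa\db$-closed $(k-1,k-1)$-form.

\begin{enumerate}
\item[(F1)] (Tosatti--Weinkove \cite{TW}.) Let $\chi_0$ be a Hermitian form and $\mu$ a positive volume form on $N$. There are a unique constant $c>0$ and a unique Hermitian form $\chi=\chi_0+\ddb u$ with $\chi^k=c\mu$.

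\item[(F2)] (Lamari \cite[Lemme 3.3]{La}.) Let $\chi$ be a real $(1,1)$-form, not necessarily closed. If $\int_N\chi\w G\ge0$ for all Gauduchon forms $G$, then $\chi+\ddb\psi\ge0$ for some quasi-plurisubharmonic function $\psi$.

\item[(F3)] (Demailly \cite{De}; see \cite[Theorem 3.2]{DP}.) Suppose that $\chi+\ddb\psi\ge h$ for a Hermitian form $h$. Then $\chi+\ddb\psi'\ge h/2$ for a quasi-plurisubharmonic function $\psi'$ which is smooth outside a proper analytic subset.

\item[(F4)] (See \cite[Lemma 2.1]{DP}.) For a proper analytic subset $Z\subset N$, patching the sums of squared moduli of local generators of its ideal gives a smooth function $D_Z\ge0$ with zero set $Z$, such that $\log D_Z$ is quasi-plurisubharmonic. The form $\ddb D_Z$ is semipositive at the points of $Z$, and its kernel at a smooth point of $Z$ is the tangent space of $Z$.
\end{enumerate}

Now let $\ome$ be a Hermitian form on $X$. For each irreducible subvariety $Y\subset X$ of positive dimension, fix a resolution $\pi:\tilde Y\to Y$ obtained by blowing up. There is an effective exceptional divisor $E$ such that $-E$ is relatively ample. Hence there are a closed real $(1,1)$-form $\beta$ and a function $\ell$ on $\tilde Y$ with
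\begin{equation}\label{eq:beta}
\ddb\ell=\beta+[E],\qquad \pi^*\ome+\delta\beta>0\quad\text{for all small }\delta>0.
\end{equation}
For $Y=X$ we take $\pi=\mathrm{id}$ and $\beta=0$. We omit $\pi^*$ in integrals over $\tilde Y$.

Let $Z\subset X$ be an analytic subset. We call a real $(1,1)$-form $\chi$ \emph{ample on $Z$} if there is a smooth function $u$ on $X$ such that $\chi+\ddb u$ is positive definite on $T_xX$ for all $x\in Z$. This is an open condition on $\chi$. The word \emph{ample} alone means ample on $X$.

The next two lemmas are the arguments of \cite{Po} and \cite{DP}. We include the proofs since our forms are not closed.

\begin{lemma}\label{lem:Po}
Let $\chi_0>0$ and $\eta\ge0$ be $(1,1)$-forms on $N$, and let $c>0$. Suppose that $\int\chi^k\ge c\int\chi^{k-1}\w\eta$ for all Hermitian forms $\chi=\chi_0+\ddb u$. Then $\int\chi_0\w G\ge\frac ck\int\eta\w G$ for all Gauduchon forms $G$.
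\end{lemma}

\begin{proof}
We may assume that $\eta\ne0$. For $r>0$ use (F1) to solve $\chi^k=b\,(\eta+r\chi_0)\w G$ with a constant $b>0$. Diagonalizing $\eta$ with respect to $\chi$ gives the pointwise inequality
\[
(\chi\w G)\cdot(\chi^{k-1}\w\eta)\ \ge\ \frac1k\,\chi^k\cdot(\eta\w G)\ \ge\ \frac bk\,(\eta\w G)^2 .
\]
We have $\int\chi\w G=\int\chi_0\w G$. The Cauchy--Schwarz inequality therefore gives
\[
\int\chi_0\w G\ \int\chi^{k-1}\w\eta\ \ge\ \frac1k\,\frac{\int\chi^k}{\int(\eta+r\chi_0)\w G}\,\Big(\int\eta\w G\Big)^2 .
\]
Apply the hypothesis and let $r\to0$.
\end{proof}

\begin{lemma}\label{lem:DP}
Let $\chi$ be a real $(1,1)$-form on $X$ and $Z\subset X$ an analytic subset. Suppose that for every irreducible $Y\subset Z$ of positive dimension there is $c>0$ such that $\int_{\tilde Y}\chi\w G\ge c\int_{\tilde Y}\ome\w G$ for all Gauduchon forms $G$ on $\tilde Y$. Then $\chi$ is ample on $Z$.
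\end{lemma}

\begin{proof}
We use induction on $\dim Z$. The case of a finite set is clear. Let $Y$ be a component of $Z$ of positive dimension. By (F2) there is $\psi$ on $\tilde Y$ with $\pi^*\chi+\ddb\psi\ge c\,\pi^*\ome$. After adding a small positive multiple of $\ell$ to $\psi$, the left side dominates a Hermitian form. By (F3) we may then assume that $\psi$ is smooth outside a proper analytic subset.

Doing this for all components, we find an analytic subset $Z'\subset Z$ of smaller dimension, containing the singular and the isolated points of $Z$, and a smooth function $\psi$ on $Z\setminus Z'$. This function is bounded above and satisfies $\chi+\ddb\psi\ge c'\ome$ on the manifold $Z\setminus Z'$, with $c'>0$. Adding a small multiple of $\log D_{Z'}$ and decreasing $c'$, we arrange that $\psi\to-\infty$ along $Z'$.

By induction there is a smooth $v$ with $\chi+\ddb v>0$ on an open neighbourhood $U$ of $Z'$. Choose a constant $R$ such that $\psi>v-R+2$ on $Z\setminus U$. Let $u$ be a regularized maximum of $\psi$ and $v-R$ on $Z$, equal to the true maximum where they differ by at least $1$. Then $u=v-R$ near $Z'$, and $\chi+\ddb u$ is positive on the tangent spaces of $Z\setminus Z'$. Extend $u$ to a smooth function on $X$ which equals $v-R$ near $Z'$. By (F4) and compactness, $\chi+\ddb(u+R'D_Z)$ is positive definite at all points of $Z$ when $R'$ is large.
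\end{proof}

\begin{proposition}\label{prop:crit}
Let $\xi$ be a real $(1,1)$-form on $X$, let $Z\subset X$ be an analytic subset, and let $t_0\in\mathbb R$. Suppose that for each irreducible $Y\subset Z$ of dimension $k\ge1$ there is a continuous function $c_Y>0$ on $[t_0,\infty)$ with the following property. Whenever $t>t_0$, the form $\xi+t\ome$ is ample on $Z$, and $\delta>0$ is small enough in terms of $Y$ and $t$, every Hermitian form
\begin{equation}\label{eq:chi}
\chi=\pi^*(\xi+t\ome)+\delta\beta+\ddb u
\end{equation}
on $\tilde Y$ satisfies
\begin{equation}\label{eq:ratio}
\int_{\tilde Y}\chi^k\ge c_Y(t)\int_{\tilde Y}\chi^{k-1}\w\ome .
\end{equation}
Then $\xi+t_0\ome$ is ample on $Z$.
\end{proposition}

\begin{proof}
The set of $t>t_0$ for which $\xi+t\ome$ is ample on $Z$ is an interval $(t_*,\infty)$. For $t>t_*$ and small $\delta$, Hermitian forms (\ref{eq:chi}) exist by (\ref{eq:beta}). Lemma \ref{lem:Po} gives
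\[
\int_{\tilde Y}(\xi+t\ome+\delta\beta)\w G\ge\frac{c_Y(t)}k\int_{\tilde Y}\ome\w G
\]
for every Gauduchon form $G$. Let $\delta\to0$ and then $t\to t_*$. By Lemma \ref{lem:DP}, $\xi+t_*\ome$ is ample on $Z$. Since ampleness is open, $t_*=t_0$.
\end{proof}

\section{Proof of the uniform stability theorem}

Let $\Ome=\ome+\phi+\ol\phi$ be a taming form and $\ka=\sup|\phi|_\ome$. If $\ka=0$ there is nothing to prove, so let $0<\ka\le1$. In this section the positive constants $c,C$, the constants in $O(\cdot)$, and the meaning of ``$\ka$ is small'' depend only on $n$. We write $\|\cdot\|$ for the $L^2$ norm defined by $\ome$ and the measure $\ome^n$, and $\Lambda$ for the contraction with $\ome$. We always integrate by parts against powers of the closed form $\Ome$ and then use $\Ome^j=\ome^j+O(\ka)$. For this reason no derivative of $\ome$ enters the constants.

\subsection{The $\pa\db$-lemma at degree $(0,2)$}

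\begin{proposition}\label{prop:ddbar}
If $\ka$ is small, then $X$ satisfies the $\pa\db$-lemma at degree $(0,2)$.
\end{proposition}

\begin{proof}
For $n=1$ there is nothing to prove. For $n=2$ a $\db$-harmonic $(0,2)$-form is the conjugate of a holomorphic $2$-form, so it is closed. Let $n\ge3$. For a $(1,0)$-form $\alpha$ define the function
\[
P\alpha=\frac{d\alpha\w\Ome^{n-1}}{\ome^n}.
\]

\emph{Step 1. Two estimates.} For a complex function $f$, Stokes' theorem gives
\[
0=n\int i\,df\w d\ol f\w\Ome^{n-1}=\|\pa f\|^2-\|\db f\|^2+O(\ka)\|df\|^2 .
\]
Hence $\|df\|\le2\|\pa f\|$ for small $\ka$. Similarly, for a $(1,0)$-form $\alpha$,
\[
0=n(n-1)\int d\alpha\w d\ol\alpha\w\Ome^{n-2}=\|\pa\alpha\|^2-\|\db\alpha\|^2+\|\Lambda\db\alpha\|^2+O(\ka)\|d\alpha\|^2 .
\]
Since $|\Lambda\db\alpha|\le C|P\alpha|+C\ka|d\alpha|$, we obtain for small $\ka$
\begin{equation}\label{eq:coercive}
\|d\alpha\|^2\le C\big(\|\pa\alpha\|^2+\|P\alpha\|^2\big).
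\end{equation}

\emph{Step 2. Every $(1,0)$-form $b$ can be written as}
\begin{equation}\label{eq:gauge}
b=a+\pa f,\qquad Pa=0,\qquad \|df\|\le C\|b\|.
\end{equation}
Up to a constant factor, $f\mapsto P\pa f$ is a real scalar elliptic operator without zeroth order term. Its kernel consists of the constants and its index is zero. Its image is therefore the space of all functions of integral zero. This space contains $Pb$, so we can solve $P\pa f=Pb$. Multiplying by $\ol f$ and integrating by parts, we get
\[
\int d\ol f\w\pa f\w\Ome^{n-1}=\int d\ol f\w b\w\Ome^{n-1}.
\]
Thus $\|\pa f\|^2\le C\ka\|df\|^2+C\|df\|\,\|b\|$, and (\ref{eq:gauge}) follows from Step 1.

\emph{Step 3. Choice of a representative.} Let $\tau$ be a $\pa$-closed $(2,0)$-form. On $(1,0)$-forms consider the sesquilinear form
\[
B(\alpha,a)=\int\pa\alpha\w d\ol a\w\Ome^{n-2}+\int P\alpha\,\ol{Pa}\ \ome^n .
\]
By (\ref{eq:coercive}), $\mathrm{Re}\,B(\alpha,\alpha)\ge c\|d\alpha\|^2$ for small $\ka$. The operator $d$ has injective symbol on $(1,0)$-forms. Hence the $(1,0)$-forms of class $W^{1,2}$, modulo the closed ones, form a Hilbert space with norm $\|d\alpha\|$. The Lax--Milgram theorem gives $\alpha$ such that
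\[
B(\alpha,a)=\int\tau\w d\ol a\w\Ome^{n-2}\qquad\text{for all }a .
\]
Since $B$ has smooth coefficients and satisfies G\aa rding's inequality, $\alpha$ is smooth. Put
\[
\sigma=\tau-\pa\alpha,\qquad \gamma=d\sigma,\qquad R=\gamma\w\Ome^{n-2}.
\]
Then $\gamma$ is of type $(2,1)$, the form $R$ is closed, and
\begin{equation}\label{eq:weak}
\int\ol a\w R=0\qquad\text{whenever }Pa=0 .
\end{equation}

\emph{Step 4. The form $\sigma$ is closed.} Write $R=R'+R''$, where $R'$ has type $(n,n-1)$ and $R''$ has type $(n-1,n)$. Then
\[
R'=\gamma\w\ome^{n-2}+O(\ka)|\gamma|,\qquad R''=O(\ka)|\gamma| .
\]
Let $b=a+\pa f$ be as in (\ref{eq:gauge}). By (\ref{eq:weak}) and $\int d\ol f\w R=0$,
\[
\Big|\int\ol b\w R'\Big|=\Big|\int\db\,\ol f\w R\Big|=\Big|\int\pa\ol f\w R''\Big|\le C\ka\|b\|\,\|\gamma\| .
\]
As $b$ is arbitrary, $\|R'\|\le C\ka\|\gamma\|$. For $3$-forms, $|\gamma\w\ome^{n-2}|$ is a fixed positive multiple of $|\Lambda\gamma|$. Hence $\|\Lambda\gamma\|\le C\ka\|\gamma\|$.

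The pairing $\gamma\w\ol\gamma\w\ome^{n-3}$ is definite on primitive $(2,1)$-forms, and the Lefschetz decomposition is orthogonal for it. Since $\gamma$ is exact,
\[
0=\Big|\int\gamma\w\ol\gamma\w\Ome^{n-3}\Big|\ge c\|\gamma\|^2-C\|\Lambda\gamma\|^2-C\ka\|\gamma\|^2 .
\]
For small $\ka$ this forces $\gamma=0$. Thus $\tau=\sigma+\pa\alpha$ with $d\sigma=0$.
\end{proof}

\subsection{Intersection numbers on subvarieties}

We now have the decomposition (\ref{eq:xi}). There is no pointwise bound for $\sigma$. The next lemma shows that it is nevertheless small on every subvariety.

\begin{lemma}\label{lem:sigma}
Let $\ka$ be small. Let $Y\subset X$ be irreducible of dimension $k\ge1$, and put $v=\int_Y\ome^k$. Then, for $a,b\ge0$ with $a+b\le k$, the numbers
\[
I_{a,b}=\int_Y\sigma^a\w\ol\sigma^b\w\Ome^{k-a-b}
\]
satisfy $|I_{a,b}|\le C\ka^{a+b}v$.
\end{lemma}

\begin{proof}
We restrict all forms to the regular part of $Y$. The bound $|\phi|\le\ka$ still holds there, and Stokes' theorem is valid on $Y$. Let $x_a$ be the $L^2$ norm of $\sigma^a|_Y$ for the measure $\ome^k$. Thus $x_0=\sqrt v$, and $x_a=0$ for $2a>k$.

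Only the component of $\Ome^{k-a-b}$ of type $(k-2a,k-2b)$ contributes to $I_{a,b}$. Each of its terms has at least $|a-b|$ factors $\phi$ or $\ol\phi$. So, for small $\ka$,
\begin{equation}\label{eq:Iab}
|I_{a,b}|\le C\ka^{|a-b|}x_ax_b,\qquad I_{a,a}\ge c\,x_a^2 .
\end{equation}
The form $\Ome-\sigma$ is cohomologous to $\xi+\ol\sigma$. For $1\le a\le k/2$ we therefore have, for reasons of type,
\[
\sum_{b=0}^{k-a}(-1)^b\binom{k-a}b I_{b,a}=\int_Y\ol\sigma^a\w(\xi+\ol\sigma)^{k-a}=0 .
\]
Isolating the term $b=a$ and using (\ref{eq:Iab}), we get $x_a\le C\sum_{b\ne a}\ka^{|a-b|}x_b$. Put $z_a=\ka^{-a}x_a$ and $z=\max_az_a$. Then
\[
z_a\le C\sum_{b<a}z_b+C\ka^2z\qquad(a\ge1).
\]
Induction on $a$ gives $z\le C(z_0+\ka^2z)$, so $z\le C\sqrt v$ for small $\ka$. The lemma now follows from (\ref{eq:Iab}).
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th:pinched}]
Put $\e=A_n\ka<1$. The constant $A_n$ is chosen below, and is in any case so large that $\ka$ is small in the above sense. We verify the hypothesis of Proposition \ref{prop:crit} for $Z=X$ and $t_0=\e-1$. For $t\ge t_0$ we have
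\begin{equation}\label{eq:t}
\max(1,|t|)\le(1+t)/\e .
\end{equation}

Let $Y$, $k$, $v$ be as in Lemma \ref{lem:sigma}, and let $\chi$ be a Hermitian form (\ref{eq:chi}). Put $m_j=\int_{\tilde Y}\chi^j\w\ome^{k-j}$. The form
\[
\Ome_\chi=\chi+t\,\pi^*(\phi+\ol\phi)=\pi^*(\xi+t\Ome)+\delta\beta+\ddb u
\]
is closed, and is cohomologous to $\pi^*\big((1+t)\Ome-\sigma-\ol\sigma\big)+\delta\beta$. Since $I_{0,0}=(1+O(\ka))v$, Lemma \ref{lem:sigma} and (\ref{eq:t}) give
\begin{equation}\label{eq:top}
\int_{\tilde Y}\Ome_\chi^j\w\Ome^{k-j}=(1+t)^j\big(1+O(\ka/\e)\big)\,v\qquad(0\le j\le k)
\end{equation}
when $\delta$ is small in terms of $Y$ and $t$. This holds uniformly in $u$.

Now expand the integrand of (\ref{eq:top}). It equals $\chi^j\w\ome^{k-j}$ plus a combination, with coefficients bounded in terms of $n$, of the forms
\[
t^a\,\chi^{j-a}\w\ome^{k-j-b}\w(\phi\w\ol\phi)^r,\qquad a+b=2r>0 .
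\]
On the dense set where $\pi$ is an immersion we diagonalize $\chi$ with respect to $\ome$. This gives
\[
0\le\chi^{j-a}\w\ome^{k-j-b}\w(\phi\w\ol\phi)^r\le C\ka^{a+b}\,\chi^{j-a}\w\ome^{k-j+a}.
\]
Put $y_j=m_j/\big((1+t)^jv\big)$ and $y=\max_jy_j$. From (\ref{eq:t}) and (\ref{eq:top}) we obtain
\[
|y_j-1|\le C\,\frac\ka\e\,(1+y)=\frac C{A_n}(1+y).
\]
Choose $A_n\ge6C$. Then $y\le7/5$, and hence $y_j\ge3/5$ for all $j$. So (\ref{eq:ratio}) holds with $c_Y(t)=(1+t)/3$.

By Proposition \ref{prop:crit}, the form $\xi-(1-\e)\ome$ is ample. That is, some closed form $\hat\ome=\xi+\ddb u$ satisfies $\hat\ome>(1-\e)\ome$. This proves (i) and (ii).

For (iii) put $v=\int_X\ome^n$ and $\eta=\hat\ome-(1-\e)\ome>0$. Lemma \ref{lem:sigma} for $Y=X$ gives $\int\hat\ome\w\Ome^{n-1}=(1+O(\ka))v$. Since also $\int\ome\w\Ome^{n-1}=(1+O(\ka))v$, we get
\[
\int|\eta|\,\ome^n\le C\int\eta\w\Ome^{n-1}\le C\e v .
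\]
As $\hat\ome-\ome=\eta-\e\ome$, statement (iii) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C0}]
Let $\Ome$ be the K\"ahler form of $(J,g)$. Then $\Ome(w,J'w)\ge(1-\delta)g(w,w)$ for every tangent vector $w$. For $\delta\le1/2$ the form $\Ome$ thus tames $J'$, and $\ka\le C\delta$ with respect to $J'$. Theorem \ref{th:pinched} gives a K\"ahler metric $g'\ge(1-A_nC\delta)(1-\delta)g$ for $J'$, provided that $A_nC\delta<1$. We may take $\delta_n=1/(A_nC+2)$.
\end{proof}

\section{Tamed threefolds}

In this section $n=3$, and we make no assumption on the size of $\phi$.

\subsection{The Hodge index inequality}

Let $\ome$ be a Hermitian form and $x$ a real $(1,1)$-form. There is a unique constant $a_\ome(x)$ such that
\begin{equation}\label{eq:a}
(x+\ddb u)\w\ome^2=a_\ome(x)\,\ome^3
\end{equation}
for some function $u$. Indeed, the elliptic operator $u\mapsto\ddb u\w\ome^2/\ome^3$ has index zero. By the maximum principle its kernel consists of the constants, and its image contains no non-zero constant. The number $a_\ome(x)$ is linear in $x$ and depends continuously on $\ome$.

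\begin{lemma}\label{lem:HI}
If $\Ome=\ome+\phi+\ol\phi$ is a taming form and $x$ is a closed real $(1,1)$-form, then $\int x^2\w\Ome\le a_\ome(x)^2\int\ome^3$.
\end{lemma}

\begin{proof}
Let $x'=x+\ddb u$ and $a=a_\ome(x)$ be as in (\ref{eq:a}). The form $x'-a\ome$ is primitive, so $(x'-a\ome)^2\w\ome\le0$. This says that $x'^2\w\ome\le a^2\ome^3$. Finally $\int x'^2\w\ome=\int x'^2\w\Ome=\int x^2\w\Ome$.
\end{proof}

\begin{proof}[Proof of {\rm(i)$\Rightarrow$(ii)$\Rightarrow$(iii)$\Rightarrow$(iv)} in Theorem \ref{th:three}]
The first implication is Hodge symmetry, and the last one is (\ref{eq:xi}). Assume (ii). A holomorphic $2$-form $\sigma$ on a compact threefold is closed, because $\int d\sigma\w d\ol\sigma=0$. We claim that $\sigma\mapsto[\ol\sigma]\in H^{0,2}(X)$ is injective.

Otherwise $\sigma=\pa b\ne0$ for a $(1,0)$-form $b$. Then $-\db b=\sigma-db$ is a closed $(1,1)$-form cohomologous to $\sigma$. By linearity there is a complex number $\lambda\ne0$ such that $x=\mathrm{Re}(-\lambda\db b)$ has $a_\ome(x)=0$. But
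\[
\int x^2\w\Ome=\frac{|\lambda|^2}2\int\sigma\w\ol\sigma\w\ome>0,
\]
which contradicts Lemma \ref{lem:HI}. Since $h^{2,0}=h^{0,2}$, every class in $H^{0,2}(X)$ therefore has a $d$-closed representative. This is (iii).
\end{proof}

From now on we assume (iv) and prove that $\xi$ is ample. Let $\cH$ be the set of all Hermitian forms $\ome=\xi+\db\alpha+\pa\ol\alpha$. It is non-empty and convex, and it does not change if we add $\ddb u$ to $\xi$. Each $\ome\in\cH$ is the $(1,1)$-part of a taming form $\Ome=\xi+d(\alpha+\ol\alpha)$, with $\phi=\pa\alpha$. Put $V=\int\xi^3$. Then
\begin{equation}\label{eq:V}
V=\int\Ome^3=\int\ome^3+6\int\ome\w\phi\w\ol\phi\ \ge\ \int\ome^3>0 .
\end{equation}
Lemma \ref{lem:HI} gives
\begin{equation}\label{eq:aV}
a_\ome(\xi)^2\int\ome^3\ge V\qquad(\ome\in\cH).
\end{equation}
In particular $a_\ome(\xi)$ never vanishes, so it has the same sign for all $\ome\in\cH$. We call it the \emph{sign of $\cH$}.

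\subsection{Volume estimates}

\begin{lemma}\label{lem:low}
Let $\ome\in\cH$ and $t_0=0$. Then the hypothesis of Proposition \ref{prop:crit} holds for every $Y$ of dimension $1$ or $2$. Consequently $\xi$ is ample on every proper analytic subset of $X$.
\end{lemma}

\begin{proof}
Let $\chi$ be as in (\ref{eq:chi}). The $(1,1)$-form $\chi-t\pi^*\ome$ is closed and cohomologous to $\pi^*\Ome+\delta\beta$. Put $v=\int_Y\ome^k$ and $V_Y=\int_Y\Ome^k\ge v$. If $k=1$, then $\int\chi=(1+t)v+O(\delta)$. If $k=2$, then
\[
\int\chi^2=(1+2t)V_Y+t^2v+O(\delta),\qquad \int\chi\w\ome=V_Y+tv+O(\delta).
\]
The errors depend on $Y$ and $t$ but not on $u$. So (\ref{eq:ratio}) holds with $c_Y=1/2$.
\end{proof}

For $\ome\in\cH$ let $I(\ome)$ be the set of $s>-1$ such that $\ome+s\xi$ is ample. It is an open interval containing $0$.

\begin{lemma}\label{lem:vol}
Let $\ome\in\cH$ and $s\in I(\ome)$, and let $\chi=\ome+s\xi+\ddb u$ be a Hermitian form. Then
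\begin{equation}\label{eq:upper}
\int\chi^3\le(1+s)^3V,\qquad \int\chi^2\w\ome\le(s^2+2s+2)V .
\end{equation}
If $s$ has the sign of $\cH$, then also
\begin{equation}\label{eq:lower}
\int\chi^3\ge\big((1+s)^{3/2}-1\big)^2V .
\end{equation}
\end{lemma}

\begin{proof}
Since $\chi/(1+s)\in\cH$, the first inequality follows from (\ref{eq:V}). The $(1,1)$-form $\eta=\chi-\ome$ is closed and cohomologous to $s\Ome$. Hence $\int\eta^2\w\ome=s^2V$ and $\int\eta\w(\ome^2+2\phi\w\ol\phi)=sV$. With (\ref{eq:V}) this gives
\[
\int\chi\w\ome^2\le\int\chi\w(\ome^2+2\phi\w\ol\phi)\le(1+s)V .
\]
The second inequality now follows from $\chi^2\w\ome=\eta^2\w\ome+2\chi\w\ome^2-\ome^3$.

To prove (\ref{eq:lower}), put $\mu=\chi^3/\int\chi^3$. For $r\in I(\ome)$ use (F1) to solve
\[
\chi_r^3=c(r)\mu,\qquad \chi_r=\ome+r\xi+\ddb u_r>0 .
\]
Then $c(r)=\int\chi_r^3$, and $\chi_s=\chi$ by uniqueness. The linearized equation is of the form (\ref{eq:a}). So by the implicit function theorem $c(r)$ and the normalized potential $u_r$ are smooth in $r$. Differentiation gives
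\[
(\xi+\ddb\dot u_r)\w\chi_r^2=\frac{c'(r)}{3c(r)}\,\chi_r^3 .
\]
Thus the form $\ome_r=\chi_r/(1+r)\in\cH$ satisfies
\[
a_{\ome_r}(\xi)=\frac{(1+r)c'(r)}{3c(r)},\qquad \int\ome_r^3=\frac{c(r)}{(1+r)^3}.
\]
It follows that $c'$ has the sign of $\cH$, and (\ref{eq:aV}) becomes
\[
\Big|\frac d{dr}\sqrt{c(r)}\Big|\ge\frac32\sqrt{(1+r)V}.
\]
If $s$ has the sign of $\cH$, then $c$ increases as $r$ moves from $0$ to $s$. Integrating and using $c(0)>0$, we obtain (\ref{eq:lower}).
\end{proof}

\subsection{Determination of the sign}

The following lemma removes the singularities of a positive current by cutting off $\alpha$ near them.

\begin{lemma}\label{lem:cut}
Let $\ome\in\cH$ and $s>-1$. Suppose that $\ome+s\xi+\ddb\psi\ge c\,\ome$ for a quasi-plurisubharmonic function $\psi$ and a constant $c>0$. Then $s\in I(\tilde\ome)$ for some $\tilde\ome\in\cH$.
\end{lemma}

\begin{proof}
By (F3) and (F4), after decreasing $c$, we may assume that $\psi$ is smooth outside a proper analytic subset $Z$ and tends to $-\infty$ along $Z$. If $Z$ is empty, take $\tilde\ome=\ome$. Otherwise, by Lemma \ref{lem:low}, we may assume that $\xi$ is positive definite on the closure of an open neighbourhood $U$ of $Z$. This only changes $\alpha$ and $\psi$ by smooth terms. Fix $p>0$ so small that $\ome+p\,\ddb\psi\ge\ome/2$.

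Given $q>0$, choose a smooth function $F$ on $\mathbb R$ with $0\le F''\le q$, such that $F'=0$ near $-\infty$ and $F'=1$ on $\psi(X\setminus U)$. Then $F(\psi)$ and $\theta=F'(\psi)$ are smooth on $X$, we have $0\le\theta\le1$, and $\theta=1$ outside $U$. Put
\begin{align*}
\ome'&=\xi+\db(\theta\alpha)+\pa(\theta\ol\alpha)\\
&=(1-\theta)\xi+\theta\ome+F''(\psi)\,(\db\psi\w\alpha+\pa\psi\w\ol\alpha).
\end{align*}
We have $\ddb F(\psi)=\theta\,\ddb\psi+F''(\psi)\,i\pa\psi\w\db\psi$. Also, for every $r>0$,
\[
\db\psi\w\alpha+\pa\psi\w\ol\alpha\ge-r\,i\pa\psi\w\db\psi-r^{-1}i\alpha\w\ol\alpha .
\]
Taking $r=p$ and $r=1$, we get
\begin{align*}
\ome'+p\,\ddb F(\psi)&\ge(1-\theta)\xi+\tfrac12\theta\ome-(q/p)\,i\alpha\w\ol\alpha,\\
\ome'+s\xi+\ddb F(\psi)&\ge(1-\theta)(1+s)\xi+c\,\theta\ome-q\,i\alpha\w\ol\alpha .
\end{align*}
In each line the sum of the first two terms on the right dominates a positive multiple of $\ome$ that is independent of $q$. So both forms are positive definite for small $q$. The form $\tilde\ome=\ome'+p\,\ddb F(\psi)$ is as required.
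\end{proof}

\begin{proposition}\label{prop:sign}
The sign of $\cH$ is positive.
\end{proposition}

\begin{proof}
Suppose that it is negative. For $\ome\in\cH$ and negative $s\in I(\ome)$, the inequalities (\ref{eq:upper}) and (\ref{eq:lower}) give $(1+s)^{3/2}\ge1/2$. Hence
\[
s_0=\inf_{\ome\in\cH}\ \inf I(\ome)
\]
lies in $[-1/2,0)$. Put
\[
\rho=\frac1{12}\big(1-(1+s_0/2)^{3/2}\big)^2\in\big(0,\tfrac1{12}\big).
\]
Choose $\ome\in\cH$ and $s\in I(\ome)$ with $s<(1-\rho)s_0$. In particular $s<s_0/2$. By Lemma \ref{lem:vol}, every Hermitian form $\chi=\ome+s\xi+\ddb u$ satisfies
\[
\int\chi^3\ge12\rho V\ge6\rho\int\chi^2\w\ome .
\]
Lemma \ref{lem:Po} and (F2) give $\psi$ with $\ome+s\xi+\ddb\psi\ge2\rho\,\ome$. Put $s'=s/(1-\rho)$, so that $-1<s'<s_0$. Then
\[
\ome+s'\xi+\ddb\frac\psi{1-\rho}\ \ge\ \frac\rho{1-\rho}\,\ome .
\]
By Lemma \ref{lem:cut}, $s'\in I(\tilde\ome)$ for some $\tilde\ome\in\cH$. This contradicts the definition of $s_0$.
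\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:three}]
We apply Proposition \ref{prop:crit} with $Z=X$ and $t_0=0$. By Lemma \ref{lem:low} only the case $Y=X$ has to be checked. Let $t>0$, and let $\chi=\xi+t\ome+\ddb u$ be a Hermitian form. By Proposition \ref{prop:sign}, all of Lemma \ref{lem:vol} applies to $\chi/t$ with $s=1/t$. It gives
\[
\int\chi^3\ge\big((1+t)^{3/2}-t^{3/2}\big)^2V\ge V,\qquad \int\chi^2\w\ome\le(1+2t+2t^2)V .
\]
So (\ref{eq:ratio}) holds with $c_X(t)=(1+2t+2t^2)^{-1}$. Therefore $\xi$ is ample, that is, $\xi+\ddb u$ is a K\"ahler form for some $u$.
\end{proof}

\section{Applications and Inoue surfaces}

\subsection{Pluriclosed and projective threefolds}

\begin{corollary}
Let $\ome$ be a pluriclosed Hermitian form on a compact complex threefold $X$. If $\pa\ome$ is $\pa\db$-exact, then $X$ is K\"ahler. In particular, a pluriclosed threefold which satisfies the usual $\pa\db$-lemma is K\"ahler.
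\end{corollary}

\begin{proof}
If $\pa\ome=\pa\db\alpha$, then $\xi=\ome-\db\alpha-\pa\ol\alpha$ is real and closed, and Theorem \ref{th:three} applies. The form $\pa\ome$ is $d$-closed and $\pa$-exact, so the $\pa\db$-lemma implies the hypothesis.
\end{proof}

\begin{corollary}
Let $X$ be a compact complex threefold with a taming form $\Ome$.
\begin{enumerate}
\item[\rm(i)] If $H^2(X,\mathcal O_X)=0$, then $X$ is projective.
\item[\rm(ii)] If $c_1(X)=\lambda[\Ome]$ in $H^2(X,\mathbb R)$ with $\lambda>0$, then $X$ is a Fano manifold. If this holds with $\lambda<0$, then $K_X$ is an ample line bundle.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i) the $\pa\db$-lemma at degree $(0,2)$ holds trivially. So $X$ is K\"ahler, and it is projective by Kodaira's embedding theorem. In (ii) let $\lambda\xi$ be the first Chern form of a Hermitian metric. Then $\Ome=\xi+d(\alpha+\ol\alpha)$ for some $(1,0)$-form $\alpha$. By Theorem \ref{th:three}, $\xi+\ddb u>0$ for some $u$. Thus $K_X^{-1}$ or $K_X$ is positive, according to the sign of $\lambda$.
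\end{proof}

\subsection{Non-trivial flat line bundles}

Theorem \ref{th:pinched} does not extend to forms with values in an arbitrary flat line bundle $L$. The Inoue surface $S^{(+)}_{N,p,q,r;t}$ has an $L$-valued K\"ahler form when the parameter $t$ is real. This form tames the nearby complex structures, and $\ka$ tends to $0$ with the size of the deformation. Yet for non-real $t$ the surface has no locally conformally K\"ahler metric \cite{Bel}.

Our argument breaks down already in Proposition \ref{prop:ddbar}. The top-degree forms used there would take values in non-trivial powers of $L$, so Stokes' theorem is not available. The obstruction computed in \cite[Proposition 7.2]{Go} shows that the $\pa\db$-lemma at degree $(0,2)$ does fail for this $L$.

\end{document}
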